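\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}[Lemma]{Proposition}
\newtheorem{cor}[Lemma]{Corollary}
\newtheorem{rem}[Lemma]{Remark}
\theoremstyle{definition}
\newtheorem*{MT}{Main Theorem}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Rigidity of Small Breathers]{Rigidity of Small Amplitude Breathers of Klein-Gordon Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for the equation $u_{tt}=u_{xx}-u+f(u)$, where $f$ is any odd analytic function with a focusing cubic term. Either there are no small single-bump breathers, or the classical small amplitude expansion converges and gives breathers of all small amplitudes. The second case is characterized by algebraic conditions on the Taylor coefficients of $f$, and these determine $f$ from a finite jet. If $f$ is superlinear and grows at most exponentially along the imaginary axis, the second case occurs only for the sine-Gordon equation. The proof uses a finite dimensional reduction in the complex domain and global continuation for an elliptic equation in a strip.
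\end{abstract}

\maketitle

\section{Introduction}\label{In}
A breather of the nonlinear Klein-Gordon equation
\begin{equation}\label{KG}
u_{tt}=u_{xx}-u+f(u)\ ,\ x\in\R,
\end{equation}
is a nonzero solution which is periodic in time and decays in space. It has long been expected that, among analytic nonlinearities, only that of the sine-Gordon equation has breathers of arbitrarily small amplitude. We show that the existence of small single-bump breathers is an algebraic property of the Taylor coefficients of $f$, which can hold only in countably many finite dimensional families. We then prove the expected rigidity for a large class of nonlinearities, with no assumption of closeness to the sine. The precise statement is at the end of Section \ref{SM}. The function $f$ is always odd and analytic near $0$.

The model case is $f(u)=u-\frac12\sin 2u$, a rescaled sine-Gordon equation, with breathers
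\begin{equation}\label{SG}
u(x,t)=2\arctan\frac{\ep\cos\om t}{\om\cosh\ep x}\ ,\ \ep^2+\om^2=1.
\end{equation}
Lu examined what remains of this family for general $f$, on both sides of $\om=1$. For $\om<1$ he found breathers with exponentially small tails \cite{Lu14}. For $\om>1$ he found solutions periodic in $x$ and $t$, after removing a set of resonant frequencies which accumulate at $1$ \cite{Lu13}. It turns out that the tails on one side and the resonances on the other are the same obstruction. The solution that decays as $x\to+\infty$ is a power series in $e^{-\ep x\pm i\om t}$, whose coefficients are rational functions of $\mu=1-\om^2$. Their nonzero poles are negative, and they correspond to the resonances of \cite{Lu13} at zero amplitude. We prove that small breathers exist exactly when all the poles in some interval $(-\mu_*,0)$ cancel.

The argument has three parts. First, we extend a small breather to complex $x$ and write it as a holomorphic function of $\ep e^{\pm i\om t}\sech\ep x$ on a polydisc independent of $\ep$. Second, the wave equation carries any such solution to a larger polydisc. This gain of compactness makes the set of solutions a finite dimensional analytic set, even at the singular value $\mu=0$. A sequence of breathers therefore lies on a family holomorphic in $\mu$, and the poles near $0$ must cancel. Third, for $\mu<0$ and imaginary $x$ and $u$, this family consists of positive solutions of an elliptic equation in a strip. We continue these solutions to large amplitude, and the cancellation of poles propagates along the branch. Once the branch passes $\om^2=\frac32$, all Taylor coefficients of $f$ are determined.

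The nonexistence of small breathers was derived formally by Segur and Kruskal \cite{SK}, who found an obstruction beyond all orders in $\ep$. Kichenassamy \cite{Ki} studied the two series used below. He showed that the expansion in $\ep$ cannot converge on a disc of radius larger than $1/\sqrt2$ unless the equation is linear, sine-Gordon or sinh-Gordon. The recursion \eqref{rec}, obtained from the poles of the third harmonic, is his idea. Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{D93,D95} proved that the family \eqref{SG} does not persist under nontrivial perturbations of the sine. Kowalczyk, Martel and Mu\~noz \cite{KMM} excluded small breathers that are odd in $x$, and Kowalczyk and Martel \cite{KM} described the possible profiles of small breathers. Gomide, Guardia, Seara and Zeng \cite{GGSZ} justified the Segur-Kruskal asymptotics. They excluded small single-bump breathers whenever a Stokes constant, which is a nonconstant analytic function of $f$, does not vanish. Their theorem leaves open the zero set of this function, which is cut out by a single equation in an infinite dimensional space.

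Our method evaluates no Stokes constant, and it applies on that zero set as well. Convergence of the expansion is here a conclusion, where in \cite{Ki} it is a hypothesis. From \cite{GGSZ} we use the description of small breathers for real $x$, and Lemma \ref{complex} is a variant of the complex estimates in that paper. The finite dimensional reduction follows the compactness idea of the Cartan-Serre finiteness theorem. Decaying solutions of elliptic equations in a strip were studied in \cite{Kg,AT}, and we continue them by the analytic theory of Dancer and Buffoni-Toland \cite{BT}, in the form given in \cite{CWW}. We do not settle the full rigidity conjecture. Without hypothesis (B) below, we reduce it to an algebraic question which remains open. Multi-bump breathers and nonlinearities with even terms are not treated.

Section \ref{SM} introduces the two series and states the result. Section \ref{Ext} extends small breathers to the complex domain. Section \ref{proof} contains the proof of the theorem.

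\section{Set Up and Main Result}\label{SM}
For a periodic function $\phi$ with Fourier coefficients $\phi_k$, put $\|\phi\|=\sum_k|\phi_k|$. This is a Banach algebra norm. We work in the complex Banach space
\[\W=\Big\{\phi(\tau)=\sum_{k\ \mathrm{odd}}\phi_ke^{ik\tau}\ \Big|\ \phi_{-k}=\phi_k,\ \|\phi\|<\infty\Big\}.\]
The letters $C,c$ denote positive constants independent of the small parameter. We assume
\begin{enumerate}
\item[(A)] $f(u)=f_3u^3+f_5u^5+\cdots$ is odd and real analytic near $0$, and $f_3>0$.
\end{enumerate}
Multiplying $u$ by a constant, we normalize $f_3=\frac23$. Note that $f$ maps a ball of $\W$ holomorphically into $\W$.

We use the terminology of \cite{GGSZ}. A breather of frequency $\om$ is a nonzero real solution of \eqref{KG} with period $2\pi/\om$ in $t$, such that $(u,u_x)\to0$ in $H^1_t\times L^2_t$ as $|x|\to\infty$. For $\sigma\in(0,1)$, it is $\sigma$-single-bump if there are no $x_1<\dots<x_5$ with
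\[\max_{i=1,3,5}\|u(x_i,\cdot)\|\le\sigma\min_{i=2,4}\|u(x_i,\cdot)\|.\]
We say that \eqref{KG} \emph{has small breathers} if, for some $\sigma$, there is a sequence of $\sigma$-single-bump breathers $u_n$, of arbitrary frequencies $\om_n$, with
\begin{equation}\label{small}
\sup_x\|u_n(x,\cdot)\|=o\big(\min\{1,\om_n^{1/2}\}\big).
\end{equation}

Put $\tau=\om t$, $\mu=\ep^2=1-\om^2$ and $\nu_k=\sqrt{k^2\om^2-1}$. For functions with values in $\W$, equation \eqref{KG} reads
\begin{equation}\label{modes}
u_k''+\nu_k^2u_k=-f(u)_k\ ,\ k\ \text{odd}.
\end{equation}
To leading order $u=2a\cos\tau$, where
\[a(x)=\ep\sech\ep x\ ,\ (a')^2=a^2(\mu-a^2).\]

The first series is in the variables $A=ae^{i\tau}$ and $B=ae^{-i\tau}$. With $\theta=A\p_A+B\p_B$ and $D=A\p_A-B\p_B$, a function $u=\Phi(A,B)$ solves \eqref{KG} if
\begin{equation}\label{Phi}
\big[\mu\theta^2-AB\,\theta(\theta+1)+(1-\mu)D^2-1\big]\Phi+f(\Phi)=0.
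\end{equation}
We only consider $\Phi=\sum\Phi_{mn}A^mB^n$ that are odd and symmetric in $(A,B)$. We write $\Phi(a)$ for the element $\Phi(ae^{i\tau},ae^{-i\tau})$ of $\W$.

The second series is in the variables $z=ye^{i\tau}$ and $w=ye^{-i\tau}$, where $y$ is a constant multiple of $e^{-\ep x}$. Substituting
\[U(z,w;\mu)=z+w+\sum_{m+n\ge3,\ m+n\ \mathrm{odd}}U_{mn}(\mu)z^mw^n\]
in \eqref{KG}, and writing $j=m+n$, $k=m-n$, we get
\begin{equation}\label{U}
\Delta_{mn}U_{mn}=-[f(U)]_{mn}\ ,\ \Delta_{mn}=k^2-1+\mu(j^2-k^2)=\nu_k^2-j^2\nu_1^2.
\end{equation}
This defines the $U_{mn}$ recursively. They are polynomials in $f_3,\dots,f_j$ and rational functions of $\mu$, with poles in $\{0\}\cup\mathcal R$, where
\[\mathcal R=\Big\{-\frac{k^2-1}{j^2-k^2}\ \Big|\ 3\le k<j,\ j,k\ \text{odd}\Big\}.\]
The two series are related by the identity $a=y/(1+y^2/4\mu)$, where $y=2\ep e^{-\ep x}$. If $\mu\in\C\setminus(\{0\}\cup\mathcal R)$ and $\Phi$ solves \eqref{Phi} with linear part $b(A+B)$, then uniqueness in \eqref{U} gives
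\begin{equation}\label{link}
U(bz,bw;\mu)=\Phi\Big(\frac{z}{1+zw/4\mu},\frac{w}{1+zw/4\mu}\Big).
\end{equation}

For odd $j\ge5$ let $\mu_j=-8/(j^2-9)$, and let $U_{j;3}$ denote the coefficient $U_{mn}$ with $m+n=j$, $m-n=3$. All coefficients of degree less than $j$ are regular at $\mu_j$. Moreover $f_j$ enters $[f(U)]_{mn}$ only through the term $\binom jm f_j$. Hence $U_{j;3}$ is regular at $\mu_j$ if and only if
\begin{equation}\label{rec}
f_j=P_j(f_3,\dots,f_{j-2}),
\end{equation}
where $P_j$ is a universal polynomial with rational coefficients. For example, $P_5=-\frac3{10}f_3^2$. The poles of $U$ and the relations \eqref{rec} are unaffected by the normalization of $f_3$.

The last part of the theorem concerns the restoring force on the imaginary axis,
\[\gamma(v)=v+if(iv)=v+f_3v^3-f_5v^5+\cdots,\]
for which we use the hypothesis
\begin{enumerate}
\item[(B)] $\gamma$ extends to a real analytic function on $\R$. For $v>0$, the quotient $\gamma(v)/v$ is nondecreasing and unbounded, and $\gamma(v)\le Ce^{Cv}$.
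\end{enumerate}

\begin{rem}
Hypothesis (B) holds for every entire $f$ of exponential type with $f_3>0$, $f_5\le0$, $f_7\ge0,\dots$. This includes all forces $u-f(u)=\int\lambda^{-1}\sin(\lambda u)\,d\varrho(\lambda)$, where $\varrho$ is a probability measure on a bounded subset of $(0,\infty)$. Examples are the multiple sine-Gordon equations with positive weights and arbitrary frequencies, the Bessel function $2J_1(u)$, and the sine integral.
\end{rem}

\begin{MT}
Let $f$ satisfy (A), with $f_3=\frac23$. The following are equivalent.
\begin{enumerate}
\item[(a)] Equation \eqref{KG} has small breathers.
\item[(b)] The small amplitude expansion converges. That is, \eqref{Phi} has a solution $\Phi(A,B,\mu)$ which is holomorphic near $0\in\C^3$, has real Taylor coefficients, and has linear part $A+B$ at $\mu=0$. In particular,
\[u(x,t)=\Phi\Big(\frac{\ep e^{i\om t}}{\cosh\ep x},\frac{\ep e^{-i\om t}}{\cosh\ep x},\ep^2\Big)\]
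is a breather for every small $\ep>0$.
\item[(c)] There is $\mu_*>0$ such that no $U_{mn}$ has a pole in $(-\mu_*,0)$.
\end{enumerate}
If these conditions hold, then \eqref{rec} holds for all sufficiently large odd $j$. If in addition $f$ satisfies (B), then $f(u)=u-\frac12\sin2u$.
\end{MT}

\begin{cor}\label{cor}
Let $f$ satisfy (A).
\begin{enumerate}
\item[(1)] If \eqref{KG} has small breathers, then for some $N$ all Taylor coefficients of $f$ are obtained from $f_3,\dots,f_N$ by \eqref{rec}. Thus such $f$ lie in a countable union of finite dimensional algebraic families.
\item[(2)] The equation $u_{tt}=u_{xx}-\mathfrak m u+f(u)$ has no small breathers for all but countably many $\mathfrak m>0$.
\end{enumerate}
\end{cor}

\section{Extension to the Complex Domain}\label{Ext}
In this section we assume (a) and construct solutions of \eqref{Phi} on a fixed polydisc.

We need the following consequence of \cite[Theorem 1.3, parts (1), (2a), (2c)]{GGSZ}, written in our normalization. Fix $y_0>0$ and let $u_n$ be breathers satisfying \eqref{small}. For large $n$, the function $u_n$ has frequency $\om=k_n\om_n$ for some integer $k_n\ge1$, where $1-\om^2=\ep_n^2$ and $0<\ep_n\to0$. After a translation in $x$ and $t$, it takes values in $\W$ as a function of $\tau=\om t$, and
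\begin{equation}\label{real}
\|u_n(x)-2a(x)\cos\tau\|\le C\ep^2a(x)\quad\text{for }\ep x\ge-y_0,
\end{equation}
where $\ep=\ep_n$. Every breather with the same frequency and the same bound in \eqref{small} is a translate of $u_n$.

\begin{Lemma}\label{even}
After a further translation, $u_n$ is even in $x$ and \eqref{real} holds for all $x\in\R$.
\end{Lemma}
\begin{proof}
Choose $y_0>1$ with $\sech(y_0-1)<\sigma/2$. The reflection of $u_n$ is a translate of $u_n$, so $u_n(2x_0-x,\tau)=u_n(x,\tau+\tau_0)$ for some $x_0,\tau_0$. Suppose $\ep x_0\le1-y_0$. Then $\|u_n\|$ takes equal values at $2x_0$ and $0$, and by \eqref{real} it is less than $\sigma$ times this value at $(1-y_0)/\ep$. This contradicts the single-bump property. Hence \eqref{real} applies at $x_0$ and at $x_0\pm1/\ep$. The first harmonic is nonzero at $x_0$, so $\tau_0\in2\pi\mathbb Z$. Comparing the norms at $x_0\pm1/\ep$ gives $\cosh(\ep x_0+1)=(1+O(\ep^2))\cosh(\ep x_0-1)$. Thus $\ep x_0=O(\ep^2)$, and we translate by $x_0$.
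\end{proof}

The poles of $a$ form the set $\Sigma=\frac{i\pi}\ep(\frac12+\mathbb Z)$. For $R\ge2$ and $\ep\le1/R$, let
\[\Omega=\{\Re x>-2\}\setminus\bigcup_{x_*\in\Sigma}\{\Re x\le R,\ |\Im(x-x_*)|\le R\}.\]

\begin{Lemma}\label{complex}
If $R$ is large and $0<\ep\le1/R$, then \eqref{modes} has a holomorphic solution $\hat u:\Omega\to\W$ with
\[\|\hat u-2a\cos\tau\|\le C|a|^3\ ,\ \hat u(x+i\pi/\ep)=-\hat u(x).\]
\end{Lemma}
\begin{proof}
The constants in this proof are independent of $R$. The set $\Omega$ is invariant under translations to the right. From $|\cosh X|^2=\sinh^2\Re X+\cos^2\Im X$ we obtain, for $x\in\Omega$ and $s\ge0$,
\[|\cosh\ep x|\ge c\ep R\ ,\ |\cosh\ep(x+s)|\ge c(|\cosh\ep x|+\ep s)e^{\ep s/2}.\]
With $d=\ep+|a|$, it follows that
\begin{equation}\label{ray}
d\le\frac CR\ ,\ |a(x+s)|\le C|a(x)|\ ,\ \int_0^\infty|a(x+s)|^2ds\le C\frac{|a(x)|^2}{d(x)}.
\end{equation}

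We look for $\hat u=2(a+\beta)\cos\tau-\frac4{3\nu_3^2}a^3\cos3\tau+W$ with $W_{\pm1}=0$. Then \eqref{modes} becomes
\[\beta''-(\ep^2-6a^2)\beta=h_1\ ,\ W_k''+\nu_k^2W_k=h_k\quad(k\ge3),\]
where $h_k=-f(\hat u)_k$ for $k\ge5$, and
\[h_1=2a^3+6a^2\beta-f(\hat u)_1\ ,\ h_3=\tfrac23a^3+\tfrac2{3\nu_3^2}(a^3)''-f(\hat u)_3.\]
The homogeneous equation for $\beta$ has the solutions
\[p=a'\ ,\ q=\ep^{-5}a'\Big(\tfrac14\sinh2\ep x+\tfrac32\big(\ep x-\tfrac{i\pi}2\big)-\coth\ep x\Big),\]
with $pq'-p'q=1$. In the strip $0\le\Im x\le\pi/\ep$, the function $q$ is holomorphic, vanishes to third order at $i\pi/2\ep$, and grows like $\ep^{-3}e^{\ep|\Re x|}$. Therefore
\begin{equation}\label{pq}
|p|\le C|a|d\ ,\ |q|\le C|a|^{-1}d^{-2}
\end{equation}
in this strip. Define a map $(\beta,W)\mapsto(\tilde\beta,\tilde W)$ by integration along horizontal rays,
\[\tilde\beta(x)=\int_x^\infty\big(p(x)q(y)-q(x)p(y)\big)h_1(y)\,dy\ ,\ \tilde W_k(x)=\int_x^\infty\frac{\sin\nu_k(y-x)}{\nu_k}h_k(y)\,dy.\]
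Both kernels are invariant when $x$ and $y$ are shifted by $i\pi/\ep$. So the map acts on holomorphic functions that change sign under this shift, and it is enough to estimate it in the strip.

Let $[\,\cdot\,]=\sup_\Omega|a|^{-3}\|\cdot\|$, and consider the set $[\beta]\le K$, $[W]\le1$, with $1\le K\le R$. On this set $|h_1|\le C|a|^5$ and $\sum_{k\ge3}|h_k|\le CK|a|^3d^2$. By \eqref{ray} and \eqref{pq}, $[\tilde\beta]\le C$ and $[\tilde W]\le CK/R$. The same estimates give, for differences,
\[[\delta\tilde\beta]\le C[\delta W]+CKR^{-2}[\delta\beta]\ ,\ [\delta\tilde W]\le CR^{-1}\big([\delta\beta]+[\delta W]\big).\]
Take first $K$ and then $R$ large. The map preserves the set and contracts the norm $R^{-1/2}[\beta]+[W]$. Its fixed point gives $\hat u$.
\end{proof}

\begin{prop}\label{poly}
There is $r_0>0$ such that, for large $n$, equation \eqref{Phi} with $\mu=\ep_n^2$ has a solution $\Phi^{(n)}$ with real coefficients, holomorphic for $|A|,|B|<r_0$, and
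\begin{equation}\label{bound}
\|\Phi^{(n)}(a)-2a\cos\tau\|\le C|a|(\ep_n+|a|)^2\quad\text{for }|a|<r_0.
\end{equation}
\end{prop}
\begin{proof}
Fix $R$ as in Lemma \ref{complex}. Any solution of \eqref{modes} which is $O(e^{-\ep x})$ as $x\to+\infty$ satisfies, for some constant $b$,
\[u_k(x)=b\,\delta_{k1}e^{-\ep x}-\int_x^\infty\frac{\sin\nu_k(y-x)}{\nu_k}f(u(y))_k\,dy\ ,\ k\ge1,\]
where $\nu_1=i\ep$. By Gronwall's inequality, it is determined by $b$. We have $b=2\ep$ for $\hat u$, and $b=2\ep(1+O(\ep^2))$ for $u_n$. Hence $u_n(x)=\hat u(x+x_n)$ with $x_n=O(\ep)$ real.

So $u_n$ is holomorphic on $\{\Re x>-1,\ \dist(x,\Sigma)>2R\}$, changes sign under the shift by $i\pi/\ep$, and satisfies $\|u_n-2a\cos\tau\|\le C|a|d^2$. It is even near $0$. By the identity theorem and the shift, it is even on the whole part of this set where $|\Re x|<1$. It therefore extends by reflection to $\{\dist(x,\Sigma)>2R\}$.

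The fibers of $a$ are the orbits of the group generated by $x\mapsto-x$ and $x\mapsto x+2\pi i/\ep$, and $u_n$ is invariant under this group. Also $|a|\ge r_0:=c/R$ where $\dist(x,\Sigma)\le2R$. Thus $u_n$ is an odd holomorphic function of $a$ for $|a|<r_0$, the singularities at $0$ and $\pm\ep$ being removable. It satisfies \eqref{bound}.

Finally, write $u_n=\sum\phi_{jk}a^je^{ik\tau}$. In the equation for $\phi_{jk}$, this coefficient is multiplied by $\mu j^2+(1-\mu)k^2-1$, which is positive unless $j=|k|=1$. Induction on $j$ shows that $\phi_{jk}=0$ for $|k|>j$. Hence $u_n$ is a power series in $A,B$, and it converges by Cauchy's estimates.
\end{proof}

\section{Proof}\label{proof}
The proof of the Main Theorem has four steps, each in its own subsection.
\begin{enumerate}
\item[(1)] The solutions of \eqref{Phi} form a finite dimensional analytic set. This gives (a)$\Rightarrow$(b).
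\item[(2)] Condition (b) implies (c), and (c) implies (a).
\item[(3)] Under (B), the family in (b) continues to a global branch of positive solutions in a strip.
\item[(4)] Along this branch, the pole of $U_{j;3}$ at $\mu_j$ cancels for every $j\ge5$.
\end{enumerate}

\subsection{Finite Dimensional Reduction}
Assume (a). Let $\mathcal B_r$ be the Banach space of odd symmetric series with norm $\sum|\Phi_{mn}|r^{m+n}$. Fix a small $r<r_0/3$. By \eqref{bound}, a subsequence of $\Phi^{(n)}$ converges in $\mathcal B_{2r}$ to a real solution $\Phi^*$ of \eqref{Phi} with $\mu=0$ and linear part $A+B$. We take $r$ so small that the norm of $\Phi^*$ in $\mathcal B_{2r}$ is less than the radius of convergence of $f$. Let $\mathcal Z\subset\mathcal B_r\times\C$ be the set of solutions $(\Phi,\mu)$ of \eqref{Phi} in a small neighborhood of $(\Phi^*,0)$.

\begin{prop}\label{finite}
$\mathcal Z$ is an analytic subset of a finite dimensional complex submanifold of $\mathcal B_r\times\C$.
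\end{prop}
\begin{proof}
We construct a holomorphic map $T$, from a neighborhood of $(\Phi^*,0)$ into $\mathcal B_{1.1r}$, such that $T(\Phi,\mu)=\Phi$ on $\mathcal Z$.

In the variable $y=\om x$, where $\om=\sqrt{1-\mu}$ may be complex, the equations for $u$ and $a$ are
\begin{equation}\label{side}
u_{yy}=u_{\tau\tau}+\om^{-2}(u-f(u))\ ,\ \frac{da}{dy}=\frac{ia^2}{\om}\sqrt{1-\frac\mu{a^2}}.
\end{equation}
We use them for real $y$ only. The principal part of the first equation does not depend on $\mu$. By Duhamel's formula, its Cauchy problem is a Volterra equation for a continuous function with values in $\W$. Solutions are unique. Near a given solution on a compact interval, they exist and depend holomorphically on $\mu$ and on the data in $\W\times\W$.

Let $a(y)$ solve the second equation with $a(0)=\alpha$, where $\alpha$ lies in one of the sectors
\[O_\pm=\{r/2<|\alpha|<1.25r,\ \pm\sin(\arg\alpha)>-0.1\}.\]
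For $\mu=0$ we have $1/a(y)=1/\alpha-iy$, so $|a(y)|^{-2}\ge0.9(|\alpha|^{-2}+y^2)$ when $\pm y\ge0$. Hence, for small $\mu$ and $0\le\pm y\le1/r$,
\begin{equation}\label{path}
r/4<|a(y)|<1.1|\alpha|\ ,\ |a(\pm1/r)|<0.9r.
\end{equation}
Given $\Phi\in\mathcal B_r$, take the Cauchy data of $\Phi(a(y))$ at $y=\pm1/r$, and solve the first equation of \eqref{side} back to $y=0$. Call the result $E_\pm(\Phi,\mu,\alpha)\in\W$. For $(\Phi^*,0)$ the solution is $\Phi^*(a(y))$, which exists on the whole interval by \eqref{path}. This holds for $\alpha$ in the compact set $\overline{O_\pm}$. So $E_\pm$ is defined, bounded and holomorphic for $(\Phi,\mu)$ near $(\Phi^*,0)$ and $\alpha\in O_\pm$. For $m+n$ odd, put
\[T(\Phi,\mu)_{mn}=\frac1{2\pi i}\oint_{|\alpha|=1.2r}E(\Phi,\mu,\alpha)_{m-n}\,\frac{d\alpha}{\alpha^{m+n+1}},\]
with $E=E_+$ on the upper half circle and $E=E_-$ on the lower one. Since $|T_{mn}|\le C(1.2r)^{-m-n}$, the map $T$ is holomorphic with values in $\mathcal B_{1.1r}$.

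Let $(\Phi,\mu)\in\mathcal Z$. If $|\alpha|<0.9r$, the path $a(y)$ stays in $\{|a|<r\}$ and $\Phi(a(y))$ solves \eqref{side}. Thus $E_\pm=\Phi(\alpha)$ for these $\alpha$. Each component of $O_+\cap O_-$ contains such points. So $E_+$ and $E_-$ together extend $\Phi(\alpha)$ holomorphically to $|\alpha|<1.25r$, and Cauchy's formula gives $T(\Phi,\mu)=\Phi$.

The inclusion $\mathcal B_{1.1r}\subset\mathcal B_r$ is compact, so the derivative of $\Phi-T(\Phi,\mu)$ is Fredholm. By Lyapunov-Schmidt reduction, the zeros of this map near $(\Phi^*,0)$ lie on a finite dimensional complex manifold. On this manifold, $\mathcal Z$ is the common zero set of the Taylor coefficients of the left side of \eqref{Phi}. These are holomorphic functions, so $\mathcal Z$ is analytic.
\end{proof}

We claim that $\mathcal Z$ has at most one point over each $\mu\notin(-\infty,0]$. Let $\Phi,\tilde\Phi$ be two such points, with linear coefficients $b,\tilde b$ close to $1$. Consider $u=\Phi(\ep\sech X)$ and $\tilde u=\tilde\Phi(\ep\sech X)$ for $|\Im X|<1$, where $\ep^2=\mu$. By \eqref{link} and analytic continuation, $\tilde u(X)=u(X-\delta)$ with $\delta=\log(\tilde b/b)$ small. The first harmonic of $\Phi(a)$ has nonzero derivative near $a=0$. So $X=0$ is the only critical point of $u_1$ in $|X|<1$, and the same is true of $\tilde u_1$. Thus $\delta=0$ and $\tilde\Phi=\Phi$.

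The points $(\Phi^{(n)},\ep_n^2)$ show that $(\Phi^*,0)$ is in the closure of $\mathcal Z\setminus\{\mu=0\}$. By Proposition \ref{finite} and the curve selection lemma, $\mathcal Z$ contains a holomorphic curve $s\mapsto(\Phi_s,s^l)$ with $\Phi_0=\Phi^*$ and $l\ge1$. By the claim, $\Phi_s$ is a holomorphic function of $\mu=s^l$. The claim and complex conjugation show that it is real for $\mu>0$. This proves (b).

\subsection{The Poles of $U$}
Assume (b). By \eqref{link}, $b(\mu)^{m+n}U_{mn}(\mu)$ is a polynomial in $1/\mu$ and the coefficients of $\Phi$. These coefficients are holomorphic in a common disc on which $b\ne0$. This gives (c). Since $\mu_j\to0$, condition (c) gives \eqref{rec} for all large $j$.

Now assume (c). We remove the poles at $\mu=0$ by taking the first harmonic as a coordinate. Let $\alpha=y+O(y^3)$ be the first harmonic of $U(ye^{i\tau},ye^{-i\tau};\mu)$. Inverting this formal series, we write
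\[U=\Psi=\sum\Psi_{mn}(\mu)\alpha^{m+n}e^{i(m-n)\tau}\ ,\ \mu\Big(\frac{y\p_y\alpha}\alpha\Big)^2=Q=\mu+\sum_{l\ge1}Q_l(\mu)\alpha^{2l}.\]
The $\Psi_{mn}$ and $Q_l$ are polynomials in $\mu$ and the coefficients of $U$, so they have no poles in $0<|\mu|<\mu_*$. With $\theta=\alpha\p_\alpha$, equation \eqref{U} becomes
\begin{equation}\label{Psi}
\big[Q\theta^2+\tfrac12(\theta Q)\theta-(1-\mu)\p_\tau^2-1\big]\Psi+f(\Psi)=0.
\end{equation}
The first harmonic of $\Psi$ is $\alpha$, so the first harmonic of \eqref{Psi} gives $(l+1)Q_l=-[f(\Psi)]_{l+1,l}$. In particular $Q_1=-1$. For $|m-n|\ge3$, equation \eqref{Psi} expresses $\Delta_{mn}\Psi_{mn}$ as a polynomial in coefficients of lower order, and $\Delta_{mn}(0)\ne0$. By induction, the $\Psi_{mn}$ and $Q_l$ are holomorphic in the full disc $|\mu|<\mu_*$.

Fix $\rho<\min\{1,\mu_*\}$, and let $|\mu|=\rho$ with $\delta=|\Im\mu|^{1/2}>0$. Then $|\Delta_{mn}|\ge\delta^2$ for all $m+n\ge3$. For a small constant $c$, we can solve \eqref{U} by contraction in $\mathcal B_{c\delta}$, and $U-z-w$ has norm at most $Cc^3\delta$. Thus $\alpha=y(1+O(c^2))$ for $|y|<c\delta$, and $\Psi,Q$ are bounded for $|\alpha|<c\delta/4$. Cauchy's estimates give
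\[\log|\Psi_{mn}(\mu)|\le(m+n)\log(C/\delta)\ ,\ \log|Q_l(\mu)|\le2l\log(C/\delta).\]
The left sides are subharmonic in the disc, and $\log\delta$ is integrable on the circle. By Poisson's formula, $|\Psi_{mn}|\le C^{m+n}$ and $|Q_l|\le C^l$ for $|\mu|\le\rho/2$. So both series converge, uniformly in such $\mu$.

For small $\mu=\ep^2>0$, the equation $\alpha''=\frac12\p_\alpha(\alpha^2Q)=\ep^2\alpha-2\alpha^3+O(\alpha^5)$ has a positive even homoclinic orbit of size $O(\ep)$, decreasing for $x>0$. Along it $(\alpha')^2=\alpha^2Q$, so by \eqref{Psi} its image under $\Psi$ is a breather. The norm of this breather is $2\alpha(x)(1+O(\ep^2))$, so it is $\sigma$-single-bump for small $\ep$. This proves (a).

\subsection{Positive Solutions in a Strip}
From now on we assume (B) and (b). Let $\Gamma(v)=\int_0^v\gamma$. By analyticity $\gamma(v)/v$ is strictly increasing. So $\gamma$ is increasing, and
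\begin{equation}\label{sup}
\gamma(v)>v\ ,\ v\gamma(v)>2\Gamma(v)\quad\text{for }v>0.
\end{equation}
Let $\om>1$ and $\nu=\nu_1=\sqrt{\om^2-1}$, so that $\mu=-\nu^2$. The substitution $u=iv$, $x=-i\xi$ leads to the elliptic problem
\begin{equation}\label{ell}
v_{\xi\xi}+\om^2v_{\tau\tau}+\gamma(v)=0\ \text{ in }S=\R\times(-\tfrac\pi2,\tfrac\pi2)\ ,\ v=0\ \text{ on }\p S.
\end{equation}
Let $\mathcal X\subset C^{2,1/2}(\overline S)$ and $\mathcal Y\subset C^{0,1/2}(\overline S)$ consist of the functions which are even in $\xi$ and in $\tau$, and whose local norms tend to $0$ as $|\xi|\to\infty$. In $\mathcal X$ we also impose the boundary condition. The left side of \eqref{ell} defines a real analytic map $\mathcal F:\mathcal X\times(1,\infty)\to\mathcal Y$. Its derivative $\mathcal F_v$ is a compact perturbation of the invertible operator
\[\mathcal L=\p_\xi^2+\om^2\p_\tau^2+1,\]
so it is Fredholm of index $0$. By odd reflection across $\p S$, we view elements of $\mathcal X$ as functions of $\xi$ with values in $\W$. Solutions in $\mathcal X$ decay exponentially, and their Hamiltonian vanishes:
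\begin{equation}\label{ham}
\int_{-\pi/2}^{\pi/2}\Big(\tfrac12v_\xi^2-\tfrac{\om^2}2v_\tau^2+\Gamma(v)\Big)d\tau=0\quad\text{for all }\xi.
\end{equation}

Let $\mathcal S$ be the set of zeros $(v,\om)$ of $\mathcal F$ with $v\ne0$ and
\[v\ge0\ ,\ v_\xi\le0\ \text{ for }\xi\ge0\ ,\ v_\tau\le0\ \text{ for }\tau\ge0.\]
Being odd and symmetric, $\Phi$ has the form $(A+B)\Theta((A+B)^2,AB,\mu)$ with $\Theta(0)=1$. Taking $\ep=i\nu$ in (b), we obtain for small $\nu>0$ the solutions
\begin{equation}\label{loc}
v=2\alpha\cos\tau\ \Theta(-4\alpha^2\cos^2\tau,-\alpha^2,-\nu^2)\ ,\ \alpha=\nu\sech\nu\xi.
\end{equation}
They form a curve $\mathcal C_0\subset\mathcal S$.

\begin{Lemma}\label{open}
$\mathcal S$ is open and closed in the set of zeros of $\mathcal F$ with $v\ne0$.
\end{Lemma}
\begin{proof}
Closedness is clear. Each of $v$, $-v_\xi$, $-v_\tau$ solves an equation $\phi_{\xi\xi}+\om^2\phi_{\tau\tau}+q\phi=0$, where $q$ is bounded and tends to $1$ at infinity. At a point of $\mathcal S$, the strong maximum principle shows that they are positive in $S$, $S\cap\{\xi>0\}$ and $S\cap\{\tau>0\}$ respectively.

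For a nearby solution, we treat the three functions in this order. The negative part $\psi$ vanishes on the boundary of the domain, so $\int\psi_\xi^2+\om^2\psi_\tau^2=\int q\psi^2$. We have $\int\psi_\tau^2\ge\int\psi^2$, and $q<(1+\om^2)/2$ outside a fixed compact set. Inside that set, $\{\psi\ne0\}$ has small measure. The H\"older and Sobolev inequalities then give $\psi=0$.
\end{proof}

\begin{Lemma}\label{height}
There are arbitrarily large $M$ such that no $(v,\om)\in\mathcal S$ with $\om\le2$ has $v(0,0)=M$.
\end{Lemma}
\begin{proof}
Let $(v,\om)\in\mathcal S$ with $\om\le2$. Testing \eqref{ell} with $\chi=\sech\xi\cos\tau$ gives $\int\gamma(v)\chi\le5\int v\chi$. Since $\gamma(v)/v\to\infty$, we get $\int\gamma(v)\chi\le C$.

Use the coordinates $p=(\xi,\tau/\om)$, in which $-\Delta v=\gamma(v)$, and let $B_\delta$ be the disc $|p|<\delta$. Both $v$ and $\gamma(v)$ are bounded in $L^1(B_{1/2})$. Hence
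\begin{equation}\label{pot}
v(p)=\frac1{2\pi}\int_{B_{1/2}}\log\frac1{|p-q|}\,\gamma(v(q))\,dq+h(p),
\end{equation}
where $h$ is harmonic and bounded in $C^1(B_{1/4})$, uniformly in $(v,\om)$. By \eqref{pot}, the integral of $v$ along each radius of $B_{1/4}$ is bounded. As $v$ decreases along radii, $v(p)\le C/|p|$ in $B_{1/4}$. So $v$ is bounded in $C^1$ near $\p B_{1/8}$, and Pohozaev's identity gives
\begin{equation}\label{poh}
\int_{B_{1/8}}\Gamma(v)=\frac1{16}\int_{\p B_{1/8}}\Big(\Gamma(v)+v_r^2-\tfrac12|\nabla v|^2\Big)\le C.
\end{equation}

Let $\Lambda=\limsup_{t\to\infty}t^{-1}\log\Gamma(t)\in[0,\infty)$ and $\Lambda_n=\Lambda+\frac1n$. Since $\Gamma(t)e^{-\Lambda_nt}\to0$, there is $M_n>n$ at which this function attains its minimum over $[1,M_n]$. With $\rho_n=\Gamma(M_n)^{-1/2}$, we have
\begin{equation}\label{peak}
\Gamma(t)\ge\rho_n^{-2}e^{-\Lambda_n(M_n-t)}\ \text{ for }1\le t\le M_n\ ,\ \gamma(M_n)\le\Lambda_n\rho_n^{-2}.
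\end{equation}
If the lemma fails, then for large $n$ there are solutions $v_n$ as above with $v_n(0)=M_n$. Along a subsequence, $v_n\to v_*$ locally uniformly in $B_{1/4}\setminus\{0\}$, and $\gamma(v_n)$ converges weakly to a measure. Let $\kappa\ge0$ be its mass at $0$. By \eqref{pot}, $v_*\ge\frac\kappa{2\pi}\log\frac1{|p|}-C$. If $\kappa>0$, then \eqref{poh} and Fatou's lemma show that $\delta^2\Gamma(\frac\kappa{2\pi}\log\frac1\delta-C)$ stays bounded as $\delta\to0$. So in all cases
\begin{equation}\label{mass}
\Lambda\kappa\le4\pi.
\end{equation}

Given $\eta>0$, choose $\delta$ with $\int_{B_\delta}\gamma(v_n)\le\kappa+\eta$ for large $n$. We have
\[\log\frac{|p-q|}{|q|}\le\log\Big(1+\frac{|p|}{\rho_n}\Big)+\log^+\frac{\rho_n}{|q|}.\]
Together with \eqref{pot} and the bound $\gamma(v_n)\le\Lambda_n\rho_n^{-2}$, this gives
\[M_n-v_n(p)\le\frac{\kappa+\eta}{2\pi}\log\Big(1+\frac{|p|}{\rho_n}\Big)+C+C_\delta|p|\quad\text{for }|p|<\delta/2,\]
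with $C$ independent of $\eta$. Fix $L$, insert this in \eqref{peak}, and integrate over $|p|<L\rho_n$. Let $n\to\infty$ and then $\eta\to0$. From \eqref{poh} and \eqref{mass} we obtain $\int_{|p|<L}(1+|p|)^{-2}dp\le C$, with $C$ independent of $L$. This is false for large $L$.
\end{proof}

\begin{Lemma}\label{comp}
Fix $M$, and let $\mathcal S_M$ be the part of $\mathcal S$ where $\om\le2$ and $v\le M$.
\begin{enumerate}
\item[(1)] For each $\delta>0$, the set $\mathcal S_M\cap\{\om\ge1+\delta\}$ is compact.
\item[(2)] Every point of $\mathcal S_M$ with $\om$ close enough to $1$ lies on $\mathcal C_0$, and $\mathcal F_v$ is invertible there.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $(v_n,\om_n)\in\mathcal S_M$. By elliptic estimates, a subsequence converges in $C^2_{\rm loc}(\overline S)$ to a solution $(v,\om)$ of \eqref{ell} and \eqref{ham}, with $v\ge0$ nonincreasing in $|\xi|$.

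(1) The limit $\phi(\tau)=v(+\infty,\tau)$ solves $\om^2\phi''+\gamma(\phi)=0$ and satisfies \eqref{ham}. Hence $\int(2\Gamma(\phi)-\phi\gamma(\phi))\,d\tau=0$, and $\phi=0$ by \eqref{sup}. Monotonicity in $\xi$ now shows that $v_n\to v$ uniformly, and Schauder estimates give convergence in $\mathcal X$. The limit is nonzero because $\mathcal L$ is invertible.

(2) Let $\om_n\to1$. The function $\int v\cos\tau\,d\tau$ is bounded, and its second derivative is $-\int(\gamma(v)-v)\cos\tau\,d\tau\le0$. So it is constant, and $v=0$ by \eqref{sup}. Since $v_n$ attains its maximum at the origin, $v_n\to0$ in $\mathcal X$.

Drop the index $n$, and write $v=2\alpha(\xi)\cos\tau+v^\perp$, where $v^\perp$ has no first harmonic. Put $\delta=\alpha(0)=\max\alpha$. On bounded functions without first harmonic, $\mathcal L$ has an inverse which is bounded uniformly as $\om\to1$. Thus $v^\perp$ and $v^\perp_\tau$ are $O(\delta^3)$, and
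\[\alpha''=\nu^2\alpha-2\alpha^3+O(\delta^5).\]
At $\xi=0$, identity \eqref{ham} gives $\nu^2\delta^2=\delta^4+O(\delta^6)$. Therefore $\alpha=\nu(\sech\nu\xi+o(1))$ for bounded $\nu\xi$, and then for all $\xi$ by monotonicity.

Let $\psi\in\mathcal X$ be either the difference between $v$ and the solution \eqref{loc}, or an element of the kernel of $\mathcal F_v$. In both cases
\[\mathcal L\psi+\nu^2\big(8\sech^2\nu\xi\,\cos^2\tau+o(1)\big)\psi=0.\]
Suppose $\psi\ne0$ along a subsequence. As before, $\psi^\perp$ is $O(\nu^2)$ relative to $\psi$, so we may normalize the first harmonic by $\max|\psi_1|=1$. In the variable $X=\nu\xi$ we get $\psi_1''=(1-6\sech^2X)\psi_1+o(1)$. This forces the maximum to be attained at bounded $X$. In the limit we find a nonzero bounded even solution of $\psi_1''=(1-6\sech^2X)\psi_1$. But the bounded solutions are the multiples of the odd function $(\sech X)'$. Hence $\psi=0$.
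\end{proof}

We use the following global continuation theorem \cite[Theorem 6.1]{CWW}. Suppose that $\mathcal F:(\mathcal X\setminus\{0\})\times(1,\infty)\to\mathcal Y$ is real analytic, with $\mathcal F_v$ Fredholm of index $0$ at every zero. Let $\mathcal C_0$ be a continuous curve of zeros, parametrized by $\om\in(1,\om_1)$, along which $\mathcal F_v$ is invertible and $v\to0$ as $\om\to1$. Then $\mathcal C_0$ is contained in a continuous curve of zeros $\mathcal C=\{(v(s),\om(s))\mid s>0\}$. This curve has a real analytic reparametrization near each $s$, and it avoids $\mathcal C_0$ for large $s$. Moreover, either
\[N(s)=\|v\|_{\mathcal X}+\|v\|_{\mathcal X}^{-1}+\om+(\om-1)^{-1}\to\infty\quad\text{as }s\to\infty,\]
or there are $s_n\to\infty$ such that $N(s_n)$ is bounded and $v(s_n)$ has no convergent subsequence. By Lemma \ref{comp}(2), the theorem applies after we shorten $\mathcal C_0$.

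\begin{prop}\label{global}
The curve $\mathcal C$ lies in $\mathcal S$, and $\om$ takes every value in $(1,2]$ on it.
\end{prop}
\begin{proof}
The first claim follows from Lemma \ref{open}. Suppose that $\om<2$ on $\mathcal C$. Since $v(0,0)$ varies continuously, Lemma \ref{height} gives $\mathcal C\subset\mathcal S_M$ for some $M$. By Lemma \ref{comp}(1), the second alternative is impossible, and the first forces $\om(s)\to1$. By Lemma \ref{comp}(2), the curve then lies on $\mathcal C_0$ for large $s$, a contradiction.
\end{proof}

\subsection{Cancellation of the Remaining Poles}
The formal decaying solutions of \eqref{ell} that come from $U$ are
\[\sum_{j\ \mathrm{odd}}(be^{-\nu\xi})^jV_j(\tau;\mu)\ ,\ V_j=i^{j-1}\sum_{m+n=j}U_{mn}(\mu)e^{i(m-n)\tau}.\]
Write $V_{j;3}=i^{j-1}U_{j;3}$. The expansion of a true solution may also contain the free mode $e^{-\nu_3\xi}\cos3\tau$. The next lemma shows that the coefficient of this mode must compensate any pole of $U_{j;3}$.

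\begin{Lemma}\label{asym}
Let $s\mapsto(v,\om)\in\mathcal S$ be real analytic near $s_0$, with $\om$ not constant. Let $J\ge5$ be the least odd integer with $J\nu\ge\nu_3$ at $s_0$. Then, for $s\ne s_0$ near $s_0$,
\begin{equation}\label{exp}
v=\sum_{j\le J}(be^{-\nu\xi})^jV_j+\mathfrak c\,e^{-\nu_3\xi}\cos3\tau+o(e^{-\nu_3\xi})\quad\text{as }\xi\to+\infty,
\end{equation}
where $b$ and $\mathfrak c+2b^JV_{J;3}$ are analytic at $s_0$, and $b(s_0)>0$.
\end{Lemma}
\begin{proof}
Extend the family to complex $s$ near $s_0$. We shrink this neighborhood finitely many times. A superscript $0$ denotes the value at $s_0$. Let $\mathcal E_\beta$ be the space of $\W$-valued functions of large $\xi$ which are holomorphic in $s$ and uniformly $O(e^{-\beta\xi})$. Variation of constants in each harmonic gives the following fact. If $\psi\in\mathcal E_0$ and $\mathcal L\psi\in\mathcal E_\beta$, where $\beta>0$ differs from all $\nu_k^0$, then
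\begin{equation}\label{fact}
\psi-\sum_{\nu_k^0<\beta}c_k(s)e^{-\nu_k\xi}\cos k\tau\in\mathcal E_\beta
\end{equation}
with $c_k$ holomorphic. Since $\mathcal Lv=O(v^3)$ and $v\to0$ uniformly, the same formula shows that $v\in\mathcal E_\beta$ for small $\beta>0$. Repeated use of \eqref{fact} gives $v-2be^{-\nu\xi}\cos\tau\in\mathcal E_\beta$ for some $\beta>\nu^0$, with $b$ holomorphic.

For real $s$, the first harmonic satisfies $v_1>0$ and $v_1''\le\nu^2v_1$. If $v_1'+\nu v_1$ were negative somewhere, it would tend to $-\infty$. So $e^{\nu\xi}v_1$ is nondecreasing, and $b>0$.

Now put
\[\bar v=\sum_{j\le J}(be^{-\nu\xi})^jV_j-2b^JV_{J;3}\,e^{-\nu_3\xi}\cos3\tau.\]
We have $J\nu^0<\nu_3^0+2\nu^0<\nu_5^0$. So the only divisor $\nu_k^2-j^2\nu^2$ with $3\le j\le J$ that can vanish at $s_0$ is $\nu_3^2-J^2\nu^2$. It occurs in $\bar v$ only through $(e^{-J\nu\xi}-e^{-\nu_3\xi})/(\nu_3^2-J^2\nu^2)$, which is holomorphic and lies in $\mathcal E_\beta$ for all $\beta<\nu_3^0$. By \eqref{U}, $\bar v$ solves \eqref{ell} up to an error which lies in $\mathcal E_\beta$ for all $\beta<\nu_3^0+2\nu^0$.

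The difference $\psi=v-\bar v$ lies in $\mathcal E_\beta$ for some $\beta>\nu^0$. Whenever $\psi\in\mathcal E_\beta$, we have $\mathcal L\psi\in\mathcal E_{\beta'}$ for all $\beta'<\min\{\beta,\nu_3^0\}+2\nu^0$. After finitely many applications of \eqref{fact}, we obtain $\psi-c_3(s)e^{-\nu_3\xi}\cos3\tau\in\mathcal E_\beta$ with $\beta>\nu_3^0$. This is \eqref{exp} with $\mathfrak c=c_3-2b^JV_{J;3}$.
\end{proof}

We can now finish the proof of the Main Theorem. The function $\om$ is not constant on $\mathcal C_0$, so by analyticity it is not constant on any arc of $\mathcal C$. Where $\nu_3/\nu$ is not an odd integer, $\mathfrak c$ is the coefficient of $e^{-\nu_3\xi}\cos3\tau$ in the expansion of $v$, and so it depends only on $(v,\om)$. By Lemma \ref{asym}, it is meromorphic in each local analytic parameter of $\mathcal C$. On $\mathcal C_0$ it vanishes, because \eqref{loc} is a convergent series in $e^{-\nu\xi}$. By the identity theorem, $\mathfrak c=0$ along all of $\mathcal C$.

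Let $j\ge5$ be odd. Since $1<1-\mu_j\le\frac32$, Proposition \ref{global} gives a point of $\mathcal C$ with $\mu=\mu_j$. There $j\nu=\nu_3$, and Lemma \ref{asym} with $J=j$ shows that $U_{j;3}$ is bounded near $\mu_j$. Thus \eqref{rec} holds for every odd $j\ge5$, and $f$ is determined by $f_3=\frac23$. The function $u-\frac12\sin2u$ satisfies (A) and (B), and it has the small breathers \eqref{SG}. So it obeys the same recursion, and $f(u)=u-\frac12\sin2u$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) restates the assertion about \eqref{rec}. In part (2), rescaling $x$ and $t$ gives \eqref{KG} with nonlinearity $f/\mathfrak m$. The corresponding $U_{mn}$ is a polynomial in $1/\mathfrak m$. Its coefficient of degree $(m+n-1)/2$ is the function $U_{mn}$ for the pure cubic $f_3u^3$. The cubic satisfies (B) and is not a sine-Gordon nonlinearity. By the Main Theorem, its series $U$ has a sequence of negative poles tending to $0$. Each of these is also a pole for $f/\mathfrak m$, except for finitely many $\mathfrak m$. So (c) fails for all $\mathfrak m$ outside a countable set.
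\end{proof}

\end{document}
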